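\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Sp}{\mathbf{S}^2}
\newcommand{\Leb}{\mathcal{L}}
\newcommand{\Haus}{\mathcal{H}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\newtheorem{thm}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Efimov's theorem for $C^1$-surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no complete $C^1$-surface in $\R^3$ has a Gauss map which is locally injective, reverses the orientation and does not decrease the area. If these conditions hold only outside a compact set, then the surface has finite area. As a consequence, the Gauss map of a $C^1\cap W^{2,2}$ isometric immersion of a complete simply connected surface with curvature $K\le-1$ must have infinitely many branch points.
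\end{abstract}

\maketitle
\tableofcontents
\noindent{\small MSC-classes 2020: 53A05, 53C45, 53C42, 35J96.}

\section{Introduction}

\subsection{Background and motivation}
Hilbert \cite{Hilbert} proved that the hyperbolic plane cannot be realized as a regular surface in $\R^3$. The extension to variable curvature was obtained by Efimov \cite{Efimov}; see \cite{KlotzMilnor} for a detailed proof and \cite{Alexandrov} for a survey.

\begin{theorem*}[Efimov]
There is no complete $C^2$-immersed surface in $\R^3$ with Gauss curvature $K\le-1$.
\end{theorem*}

The regularity hypothesis cannot simply be dropped. The statement fails for isometric immersions of class $C^1$ by the work of Nash and Kuiper \cite{Nash,Kuiper}. It also fails for much milder singularities: Rozendorn \cite{Rozendorn62} constructed a complete $C^1$-surface which is smooth, with $K\le-1$, away from isolated points.

A surface which is not $C^2$ can have \emph{branch points}, namely points having no neighbourhood on which the Gauss map is injective. They cannot occur on a $C^2$-surface with $K<0$. Surfaces with isolated singular points, and the effect of branching at these points on Efimov's theorem, were studied by Rozendorn \cite{Rozendorn66}. Branch points have since appeared in the theory of thin elastic sheets, where the natural regularity is $W^{2,2}$. Shearman and Venkataramani \cite{SV} use them to build $C^{1,1}$ isometric immersions of large hyperbolic discs, whose second derivatives jump along a network of curves.

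These examples lead to the following question. \emph{Is branching the only way in which a non-smooth surface can escape Efimov's theorem?} The classical proof does not decide this, since it works with the pointwise differential of the Gauss map. In this paper we answer the question affirmatively. No derivative of the Gauss map is required, not even a weak one, and there is no restriction on the size of the singular set.

\subsection{Complete $C^1$-surfaces}
Let $X:M\to\R^3$ be a $C^1$-immersion of a connected oriented surface without boundary, with area measure $\mu$ and Gauss map $\nu:M\to\Sp$. We say that $X$ \emph{satisfies condition} (E) on an open set $U\subseteq M$ if
\begin{enumerate}
\item[(E1)] $\nu|U$ is locally injective and reverses the orientation;
\item[(E2)] $\mu(S)\le\Haus^2(\nu(S))$ for every Borel set $S\subseteq U$ on which $\nu$ is injective.
\end{enumerate}
For a $C^2$-immersion, (E) is equivalent to $K\le-1$ on $U$. In general it describes a surface without branch points whose extrinsic curvature, measured by the area of the spherical image as in \cite{Pogorelov}, is at most $-1$. Non-orientable surfaces are treated by passing to the double cover.

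\begin{thm}[cf.\ Theorem \ref{thm Efimov}]\label{intro Efimov}
No complete $C^1$-immersion $X:M\to\R^3$ satisfies {\rm(E)} on $M$.
\end{thm}

Finitely many branch points, or any other compactly supported modification, leave room only for surfaces of finite area.

\begin{thm}[cf.\ Theorem \ref{thm ends}]\label{intro ends}
If a complete $C^1$-immersion $X:M\to\R^3$ satisfies {\rm(E)} outside a compact set, then $\mu(M)<\infty$.
\end{thm}

\noindent For $C^2$-immersions, Theorem \ref{intro ends} is due to G\'alvez, Mart\'inez and Teruel \cite{GMT}; see also Mendon\c{c}a \cite{Mendonca}. The end of the pseudosphere shows that $M$ need not be compact.

\subsection{Isometric immersions}
Theorem \ref{intro ends} applies to the two standard classes of non-smooth isometric immersions in which a weak form of the Theorema Egregium holds.

\begin{thm}[cf.\ Theorem \ref{thm isometric}]\label{intro isometric}
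Let $(M,g)$ be a smooth complete oriented surface with $K\le-1$ and infinite area, for instance a simply connected one. Let $X:M\to\R^3$ be an isometric immersion of class $C^1\cap W^{2,2}_{\rm loc}$, or of class $C^{1,\alpha}_{\rm loc}$ with $\alpha>\frac23$. Then the set of branch points of $X$ is unbounded. In the first case it is an infinite discrete set.
\end{thm}

\subsection{An oscillation estimate}
We keep the plan of Efimov's proof. We show that the spherical image has no concave boundary point, deduce that it is convex, and conclude that the area is finite. The parabolic model of a concave point, and the use of the area bound to find short cross-cuts, also come from \cite{Efimov,KlotzMilnor}.

The main difficulty is the first step. We study the inverse $y$ of the gradient map of a local graph, and we prove in Theorem \ref{thm oscillation} the following estimate: \emph{if $y_1$ is constant along a curve which cuts a cap from a horizontal half-plane, then inside the cap $y_1$ differs from that constant by at most the height above the tip.} It rests on a weighted integral inequality for the Hessian determinant, in the spirit of Heinz's argument \cite{Heinz}, which we obtain without second derivatives. We then apply the estimate to the nested level curves which cross a shortest path running towards the concave point. The resulting bounds telescope, and the path has bounded length. In particular this gives a short proof of Efimov's original theorem.

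\section{Notation and background}

We denote by $B_r$ the open disc of radius $r$ centred at $0\in\R^2$, and by $\bullet$ the scalar product. The sphere $\Sp$ is oriented by its outer normal and $\dist$ is its geodesic distance. A $C^1$-immersion induces a length distance $d$ on $M$, and it is \emph{complete} if $d$ is complete. In this case closed bounded sets are compact, by the Hopf--Rinow theorem for length spaces.

\subsection{Plane topology}
We use the Phragm\'en--Brouwer property (cf.\ \cite[Chapter II, \S4]{Wilder}): \emph{if a closed subset of an open or closed half-plane separates two points, then one of its connected components separates them.}

We also use Bendixson's formula \cite[Chapter VII, Theorem 9.1]{Hartman}. Suppose that a continuous vector field with unique trajectories is defined near $\overline{B_r}$ and vanishes only at $0$. Then its index is $1+(e-h)/2$, where $e$ and $h$ are the numbers of elliptic and hyperbolic sectors. These sectors are bounded by half-trajectories which start on $\partial B_r$, stay in $B_r$ and tend to $0$.

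\begin{lemma}\label{lem sectors}
Suppose $v$ is $C^1$ near $\overline{B_r}$, $v(0)=0$, $\nabla v(0)=0$, and $\nabla v$ is injective and reverses the orientation. Then $\{v=0\}$ contains four arcs from $0$ to $\partial B_r$ which, inside $B_r$, meet only at $0$. In particular $0$ is not a local extremum of $v$.
\end{lemma}

\begin{proof}
The field $\eta\mapsto|\eta|\,(-\partial_2v(\eta),\partial_1v(\eta))$ has index $-1$. Its trajectories are unique: at $0$ because the field is $O(|\eta|)$, and elsewhere because they move with non-zero speed along regular level curves of $v$. Hence $h\ge4$. The function $v$ vanishes on every half-trajectory tending to $0$, and it changes sign across it.
\end{proof}

\subsection{Legendre pairs}

\begin{definition}\label{def pair}
Let $G\subseteq\R^2$ be open. Two maps $u:G\to\R$ and $y:G\to\R^2$ form a \emph{Legendre pair} if every point of $G$ has an open neighbourhood $W$ for which there are an open set $V\subseteq\R^2$ and $v\in C^1(V)$ such that
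\begin{enumerate}
\item $\nabla v:V\to W$ is an orientation-reversing homeomorphism;
\item $\Leb^2(S)\le\Leb^2(\nabla v(S))$ for every Borel set $S\subseteq V$;
\item $y(x)=(\nabla v)^{-1}(x)$ and $u(x)=x\bullet y(x)-v(y(x))$ for $x\in W$.
\end{enumerate}
\end{definition}

Thus $y$ is a local homeomorphism, and for every Borel function $\varphi\ge0$ on $G$
\begin{equation}\label{eq area}
\int_{\R^2}\ \sum_{x\in y^{-1}(\eta)}\varphi(x)\,d\eta\le\int_G\varphi\,dx .
\end{equation}
If $e\ne0$, the level sets of $y\bullet e$ are topological $1$-manifolds, and $y$ maps each of their components homeomorphically onto an open interval of a straight line.

\begin{remark}\label{rmk invariance}
If $(u,y)$ is a Legendre pair, so is $(-u,-y)$. If $T$ is linear with $\det T=1$ and $b\in\R^2$, then $x\mapsto\big(u(Tx+b),\,T^*y(Tx+b)\big)$ is a Legendre pair. The corresponding local functions are $\eta\mapsto-v(-\eta)$ and $T^*\eta\mapsto v(\eta)-b\bullet\eta$.
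\end{remark}

\subsection{Lifts}\label{sec lifts}
The map
\[
\psi(x)=\frac{(-x,1)}{\sqrt{1+|x|^2}}
\]
is an orientation-preserving diffeomorphism of $\R^2$ onto the open upper hemisphere. It sends segments to geodesic arcs and does not increase the area.

Suppose $X$ satisfies (E) on $U$. By invariance of domain $\nu|U$ is a local homeomorphism. A \emph{lift} over $G\subseteq\R^2$ is a continuous map $\sigma:G\to U$ with $\nu\circ\sigma=\psi$. Two lifts over a connected set coincide if they agree at one point.

If $G$ is open and $X\circ\sigma=(y,z)\in\R^2\times\R$, then $(x\bullet y-z,\,y)$ is a Legendre pair. Indeed, near each point of $\sigma(G)$ the surface is the graph of a $C^1$-function $v$ with normal $\psi(\nabla v)$. Condition (E1) gives (1) of Definition \ref{def pair}. Condition (E2) gives (2), since neither $\psi$ nor the vertical projection increases the area. Moreover, if $G$ is bounded, then for every path $\beta$ in $G$ the length of $\sigma\circ\beta$ is at most a constant times the length of $y\circ\beta$.

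\section{Differentiability of the Legendre transform}

If $v$ is $C^2$ with invertible Hessian, the chain rule gives $\nabla u=y$. In our setting the image of a segment under $y$ need not be rectifiable, and we replace the chain rule by the usual deformation argument for a mountain pass.

\begin{lemma}\label{lem Legendre}
If $(u,y)$ is a Legendre pair on $G$, then $u\in C^1(G)$ and $\nabla u=y$.
\end{lemma}

\begin{proof}
Fix $x_0\in G$ and set $y_0=y(x_0)$. Replacing $v(\eta)$ by $v(y_0+\eta)-v(y_0)-x_0\bullet\eta$ replaces $u(x)$ by $u(x_0+x)-u(x_0)-y_0\bullet x$. So we assume $x_0=y_0=0$ and $v(0)=0$, and we prove that $u(x)=o(|x|)$.

Let $\epsilon>0$ be such that $\overline{B_{2\epsilon}}\subseteq V$. The arcs of Lemma \ref{lem sectors} cut $B_{2\epsilon}$ into four sectors. Take short initial pieces of two opposite arcs, and prolong each by a short segment in the direction of $-\nabla v$. This gives a path $\beta$ in $B_\epsilon\cap\{v\le0\}$ whose endpoints $p$ and $q$ belong to $\{v<0\}$ and lie in different sectors. In particular
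\begin{equation}\label{eq not joined}
\textrm{$p$ and $q$ cannot be joined in $B_{2\epsilon}\cap\{v<0\}$.}
\end{equation}

Let $m>0$ be the minimum of $|\nabla v|$ on $\overline{B_{2\epsilon}}\setminus B_\epsilon$. Given $x\ne0$, we set $\theta=2\epsilon|x|$ and $g(\eta)=v(\eta)-x\bullet\eta$. We assume that $x\in W$ is so small that $|x|<m/24$ and $2\theta<\min\{|v(p)|,|v(q)|\}$. Notice that $|g-v|\le\theta$ on $\overline{B_{2\epsilon}}$, and that the only critical value of $g$ is $-u(x)$. We claim that $|u(x)|\le2\theta$.

Otherwise $\nabla g\neq0$ on the compact set $Z=\overline{B_{2\epsilon}}\cap\{|g|\le2\theta\}$. Choose a smooth field $Y$ with $|Y|\le1$ and $\nabla g\bullet Y\le-|\nabla g|/2$ on $Z$. We have $g\le\theta$ on $\beta$. Move each point of $\beta$ along $Y$ until $g=-2\theta$, leaving fixed the points where $g\le-2\theta$. A trajectory crossing $B_{2\epsilon}\setminus B_\epsilon$ would lower $g$ by at least $\epsilon m/4>3\theta$, so all trajectories stay in $B_{2\epsilon}$. They stop after a finite time, which depends continuously on the starting point. The final positions form a path on which $v\le-\theta$. On the trajectory of $p$ we have $v\le g(p)+\theta\le v(p)+2\theta<0$, and likewise for $q$. This contradicts \eqref{eq not joined}.

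Hence $|u(x)|\le4\epsilon|x|$ for all small $x$.
\end{proof}

\section{The oscillation estimate}

\begin{theorem}\label{thm oscillation}
Let $H=\{x_2<0\}$, let $G\subseteq H$ be open and convex, and let $(u,y)$ be a Legendre pair on $G$. Suppose that $F\subseteq G$ is non-empty, bounded and closed relative to $H$, and that $y_1=c$ on $H\cap\partial F$. Then, with $s_0=\min_Fx_2$,
\[
|y_1(x)-c|\le x_2-s_0\qquad\textrm{for every $x\in F$.}
\]
\end{theorem}

\begin{proof}
By Remark \ref{rmk invariance} it is enough to bound $y_1-c$ from above. For $a\ge c$ and $s<0$ we define
\[
D(a,s)=F\cap\{y_1>a,\ x_2<s\},\qquad F^s=\{p\in\R:(p,s)\in F\}.
\]
The set $F\cap\{y_1>c\}$ is open, since it does not meet $\partial F$.

Fix $a>c$ and $s<0$, and let $\Gamma=F\cap\{y_1=a,\ x_2<s\}$. This is a $1$-manifold which is closed in the half-plane $\{x_2<s\}$, and its closure in $\R^2$ is a compact subset of the interior of $F$. Each component $\gamma$ of $\Gamma$ is parametrized by $y_2$ over a bounded open interval. Since $y$ is a homeomorphism near every accumulation point, $\gamma$ has two endpoints. They lie on $\{x_2=s\}$, and they are distinct because $y_2$ takes different values at them. We denote them by $(p_\gamma,s)$ and $(q_\gamma,s)$, with $p_\gamma<q_\gamma$.

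Put $w(p)=u(p,s)-ap$. By the convexity of $G$ this function is defined on an interval, and $w'(p)=y_1(p,s)-a$ by Lemma \ref{lem Legendre}. Along $\gamma$ the function $z=x\bullet y-u$ is locally equal to $v(a,y_2)$, so $dz/dy_2=x_2$. At the endpoints of $\gamma$ we have $w=sy_2-z$. Therefore
\begin{equation}\label{eq arc}
|w(q_\gamma)-w(p_\gamma)|=\int_\gamma(s-x_2)\,|dy_2| .
\end{equation}

The components of $\Gamma$ form a locally finite family of disjoint cross-cuts of $\{x_2<s\}$. Each component $A$ of $D(a,s)$ is a bounded component of their complement. Consequently $A$ is the region enclosed by one arc $\gamma_0$, from which the disjoint closed regions enclosed by at most countably many other arcs $\gamma_1,\gamma_2,\ldots$ have been removed. Set
\[
J_A=(p_{\gamma_0},q_{\gamma_0})\setminus\bigcup_{i\ge1}(p_{\gamma_i},q_{\gamma_i}).
\]
Since $J_A\times\{s\}\subseteq\overline A$, we have $w'\ge0$ on $J_A$, and
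\[
\int_{J_A}w'\,dp\le\sum_{i\ge0}|w(q_{\gamma_i})-w(p_{\gamma_i})| .
\]
Every $p\in F^s$ with $w'(p)>0$ belongs to some $J_A$. Every arc borders only one component $A$, because $y_1-a$ changes sign across it. Summing over $A$ and using \eqref{eq arc}, we obtain
\[
\int_{F^s}(y_1(p,s)-a)_+\,dp\le\int_\Gamma(s-x_2)\,|dy_2| .
\]
We integrate over $a\in(b,\infty)$ and apply \eqref{eq area}. This gives
\begin{equation}\label{eq Caccioppoli}
\frac12\int_{F^s}(y_1(p,s)-b)_+^2\,dp\le\int_{D(b,s)}(s-x_2)\,dx\qquad\textrm{for $b\ge c$ and $s<0$.}
\end{equation}

Now define
\[
m_k(s)=\frac1{k!}\int_{F^s}(y_1(p,s)-c)_+^k\,dp\qquad\textrm{for $k\ge1$ and $s_0\le s<0$.}
\]
The choice $b=c$ in \eqref{eq Caccioppoli} yields $m_2(s)\le(\diam F)(s-s_0)^2/2$. Multiplying \eqref{eq Caccioppoli} by $(b-c)^{k-1}/(k-1)!$ and integrating over $b>c$ yields
\[
m_{k+2}(s)\le\int_{s_0}^s(s-t)\,m_k(t)\,dt .
\]
By induction $m_{2k}(s)\le(\diam F)(s-s_0)^{2k}/(2k)!$. The factorials cancel, and
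\[
\|(y_1(\cdot,s)-c)_+\|_{L^{2k}(F^s)}\le(\diam F)^{1/2k}\,(s-s_0).
\]
We let $k\to\infty$. Since $y_1$ is continuous and $F\cap\{y_1>c\}$ is open, the resulting bound holds at every point.
\end{proof}

\section{Concave boundary points}

In this section we extend Efimov's main lemma to Legendre pairs. We fix $0<r_0\le1$, we set
\[
P=\{x\in\R^2:0<|x|\le r_0,\ x_2\le x_1^2\},
\]
and we let $(u,y)$ be a Legendre pair on an open set containing $P$. Notice that $P$ is homeomorphic to a closed half-plane. The \emph{length} of a path $\beta$ in $P$ always means the Euclidean length of $y\circ\beta$.

\begin{theorem}\label{thm concave}
Let $\phi:P\to\R$ be continuous, and suppose that $|\phi(x)-\phi(x')|$ does not exceed the length of any path in $P$ from $x$ to $x'$. Then $\liminf_{x\to0}\phi(x)<\infty$.
\end{theorem}

\begin{proof}
Suppose that $\phi(x)\to\infty$ as $x\to0$, so that the sublevel sets of $\phi$ are compact. Choose $\phi_0$ with $\phi\le\phi_0$ on $P\setminus B_{r_0/2}$. Let $x_*=(0,-r_0)$, and choose $x^*=(0,-\epsilon)\in P$ with
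\begin{equation}\label{eq deep}
\phi(x^*)>\phi_0+100 .
\end{equation}
Since $y$ is a local homeomorphism, any two interior points of $P$ are joined by a path of finite length. We move $x_*$ slightly into the interior of $P$, keeping it outside $B_{r_0/2}$. Paths of bounded length issuing from $x_*$ stay in a compact set, and they are equicontinuous when parametrized by length. Hence there is a shortest path $\alpha:[0,\ell]\to P$ from $x_*$ to $x^*$, parametrized by length.

\medskip
\emph{Step 1: chords.} Let $f=y\bullet e$ with $e\ne0$. We call $t\in(0,\ell)$ \emph{$f$-regular} if $f\circ\alpha$ has a non-zero derivative at $t$. By the one-dimensional area formula, for every interval $I$,
\begin{equation}\label{eq indicatrix}
\Var(f,I):=\int_I|(f\circ\alpha)'|\,dt=\int_\R\#\{t\in I:\textrm{$t$ is $f$-regular},\ f(\alpha(t))=c\}\,dc .
\end{equation}
For an $f$-regular $t$, the \emph{chord} $\gamma^f_t$ is the component of $P\cap\{f=f(\alpha(t))\}$ which contains $\alpha(t)$. It is mapped by $y$ homeomorphically onto an interval of a line.

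The path $\alpha$ meets $\gamma_t^f$ only at time $t$. Indeed, if $\alpha(t')\in\gamma^f_t$, then by minimality $y\circ\alpha$ is a straight segment between $t$ and $t'$. So $f\circ\alpha$ is constant there, which forces $t'=t$. In particular, distinct $f$-regular times have disjoint chords.

For small $\tau>0$, the level set of $f$ through $\alpha(t)$ separates $\alpha(t-\tau)$ from $\alpha(t+\tau)$, and it meets $\alpha([t-\tau,t+\tau])$ only at $\alpha(t)$. By the Phragm\'en--Brouwer property, $\gamma^f_t$ separates $\alpha([0,t))$ from $\alpha((t,\ell])$ in $P$. Let $O^f_t$ be the component of $P\setminus\gamma^f_t$ containing $x_*$, and set $F^f_t=P\setminus O^f_t$. Then $F^f_t$ is closed in $P$, it contains $x^*$ and $\gamma^f_t$, and its boundary relative to $P$ lies in $\gamma^f_t$.

These sets are nested. For two functions $f$ and $f'$ as above,
\begin{equation}\label{eq nested}
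t<t'\quad\textrm{and}\quad\gamma^f_t\cap\gamma^{f'}_{t'}=\varnothing\qquad\Longrightarrow\qquad F^{f'}_{t'}\subseteq F^f_t\setminus\gamma^f_t .
\end{equation}
In fact $\gamma^{f'}_{t'}$ is connected, misses $\gamma^f_t$ and contains $\alpha(t')\notin O^f_t$. It therefore misses the connected set $O^f_t\cup\gamma^f_t$, which must then lie in $O^{f'}_{t'}$.

We record two further consequences of \eqref{eq indicatrix}.
\begin{enumerate}
\item[(a)] \emph{Suppose $|e|=1$, $\eta=\Var(f,I)>0$, and the $f$-chords with times in $I$ lie in a Borel set $S$ of positive measure. Then one of them has length at most $2\Leb^2(S)/\eta$.} Otherwise we integrate their lengths over the levels $c$, and we contradict \eqref{eq area}.
\item[(b)] \emph{If $f$ is injective on a compact arc $\gamma$, then the times whose $f$-chords meet $\gamma$ contribute at most $\Leb^1(f(\gamma))$ to \eqref{eq indicatrix}.} Indeed, there is at most one such chord at each level.
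\end{enumerate}

\medskip
\emph{Step 2: nested chords.} For $a\in\R$ we define
\[
f_a=y_1+2ay_2,\qquad h_a(x)=2ax_1-a^2-x_2=x_1^2-x_2-(x_1-a)^2 .
\]
The half-plane $\{h_a>0\}$ lies below the tangent to the parabola at $(a,a^2)$. We claim the following.
\begin{enumerate}
\item[(c)] \emph{The $f_a$-regular times $t$ such that $F^{f_a}_t\subseteq B_{r_0/2}$ and $0<\sup_{F^{f_a}_t}h_a\le\delta$ contribute at most $\delta$ to the integral \eqref{eq indicatrix} for $f_a$.}
\end{enumerate}
Denote the supremum by $\delta(t)$. It is attained because $h_a(0)\le0$, and it is attained only on $\gamma^{f_a}_t$. Let $t<t'$ be two such times, and let $x'\in\gamma^{f_a}_{t'}$ satisfy $h_a(x')=\delta(t')$. By \eqref{eq nested} we have $x'\in F^{f_a}_t\setminus\gamma^{f_a}_t$, so $\delta(t')<\delta(t)$.

We pass to the coordinates $(x_1,-h_a)$. By Remark \ref{rmk invariance} we obtain a Legendre pair in which $y_1$ is replaced by $f_a$. Theorem \ref{thm oscillation}, applied with $G=B_{r_0}\cap\{h_a>0\}$ and $F=F^{f_a}_t\cap\{h_a>0\}$ at the point $x'$, gives
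\[
|f_a(\alpha(t'))-f_a(\alpha(t))|\le\delta(t)-\delta(t').
\]
Thus $t$ is determined by $\delta(t)$, and the level $f_a(\alpha(t))$ is a $1$-Lipschitz function of $\delta(t)$. We extend this function to $[0,\delta]$ with the same Lipschitz constant. The integral of its multiplicity is at most $\delta$, which proves (c).

\medskip
\emph{Step 3: a first barrier.} Let $t_0$ be the last time at which $\phi\circ\alpha=\phi_0+2$. By \eqref{eq deep},
\begin{equation}\label{eq long}
\ell-t_0>98 .
\end{equation}
On $[t_0,t_0+4\pi]$ one of the functions $(y_1\pm y_2)/\sqrt2$ has variation at least $2\pi$. By (a), with $S=P$, it has a chord $\gamma_*$ of length at most $1$ at some time $t_1\in[t_0,t_0+4\pi]$. Since $\phi\ge\phi_0+1$ on $\gamma_*$, this chord lies in $B_{r_0/2}$. Since $P\setminus B_{r_0/2}$ is connected, the corresponding set $F$ lies in $B_{r_0/2}$ too.

We call an $f$-regular time $t>t_1$ \emph{$f$-good} if $\gamma^f_t\cap\gamma_*=\varnothing$. In this case $F^f_t\subseteq B_{r_0/2}$ by \eqref{eq nested}, and all later $f$-regular times are $f$-good. Both $y_1$ and $y_2$ are injective on $\gamma_*$. By (b), the times in $(t_1,\ell)$ which are not good contribute at most $1$ to the variation of either function. Since $h_0(x^*)>0$, we can apply (c) with $a=0$ to the $y_1$-good times, and we get
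\begin{equation}\label{eq y1}
\Var(y_1,[t_1,\ell])\le2 .
\end{equation}

\medskip
\emph{Step 4: the variation of $y_2$.} For a $y_2$-good time $t$ we define
\begin{align*}
\rho(t)&=\sup\{|a|:F^{y_2}_t\cap\{h_a>0\}\ne\varnothing\}\\
&=\sup\Big\{|x_1|+\sqrt{x_1^2-x_2}:x\in F^{y_2}_t,\ x_2<x_1^2\Big\}.
\end{align*}
This function is non-increasing and takes values in $(0,2)$. Fix $r=2^{-k}$ with $k\ge0$. Let $I$ be the smallest interval containing the $y_2$-good times with $r<\rho\le2r$, and suppose that $\eta=\Var(y_2,I)>0$.

Every $y_2$-regular time $t\in I$ is good and satisfies $r<\rho(t)\le2r$. Apart from points of the parabola, the sets $F^{y_2}_t$ therefore lie in
\[
\{|x_1|\le2r,\ 0<x_1^2-x_2\le4r^2\},
\]
which has area $16r^3$. Divide $I$ into three intervals with equal variation of $y_2$. By (a) there are $y_2$-regular times $s$ in the first interval and $s'$ in the third whose chords have length at most $96r^3/\eta$. Choose $b$ with $|b|>r$ such that $F^{y_2}_{s'}$ meets $\{h_b>0\}$.

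Let $a\in\{0,b\}$. The function $f_a$ differs from $y_1$ by a constant on each $y_2$-chord. By (b), the $f_a$-chords which meet $\gamma^{y_2}_s$ or $\gamma^{y_2}_{s'}$ contribute at most $192r^3/\eta$ to $\Var(f_a,[s,s'])$. For every other $f_a$-regular time $t\in(s,s')$, \eqref{eq nested} gives $F^{y_2}_{s'}\subseteq F^{f_a}_t\subseteq F^{y_2}_s$. So (c) applies to these times with $\delta=4r^2$. Since $2by_2=f_b-f_0$, we conclude that
\[
\frac{2r\eta}3\le\Var(f_b,[s,s'])+\Var(f_0,[s,s'])\le2\Big(\frac{192r^3}\eta+4r^2\Big).
\]
This implies $\eta\le31r$. Summing over $k$, and adding the times which are not good, we obtain
\begin{equation}\label{eq y2}
\Var(y_2,[t_1,\ell])\le63 .
\end{equation}
By \eqref{eq y1} and \eqref{eq y2} we have $\ell-t_0\le4\pi+65$, which contradicts \eqref{eq long}.
\end{proof}

\section{Convexity of the spherical image and Efimov's theorem}

Throughout this section $X:M\to\R^3$ is a complete $C^1$-immersion which satisfies (E) on $U=M\setminus C$, where $C$ is compact. We fix a compact neighbourhood $C'$ of $C$, with $C'=\varnothing$ if $C=\varnothing$.

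For $p,q\in U$, let $\varrho(p,q)\in[0,\infty]$ be the infimum of the spherical lengths of $\nu\circ\beta$ over the paths $\beta$ in $U$ from $p$ to $q$. This distance induces the topology of $U$, and $\dist(\nu(p),\nu(q))\le\varrho(p,q)$. We denote its open balls by $B_\varrho(q,r)$, and we set
\[
R(q)=\min\{\pi,\varrho(q,C'\cap U)\}>0\qquad\textrm{for $q\in M\setminus C'$.}
\]

\begin{definition}
A point $p\in U$ is \emph{visible from $q$} if some path in $U$ from $q$ to $p$ is mapped by $\nu$ to a constant-speed geodesic of length less than $\pi$.
\end{definition}

In this case $\varrho(p,q)=\dist(\nu(p),\nu(q))$. Lifts of paths under a local homeomorphism are unique and stable under small perturbations. Hence the set of points visible from $q$ is open, and $\nu$ is injective on it.

\begin{lemma}\label{lem visible}
If $q\in M\setminus C'$, then every point of $B_\varrho(q,R(q))$ is visible from $q$.
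\end{lemma}

\begin{proof}
The ball is connected, so it suffices to show that a point $p$ of the ball is visible if it is a limit of visible points. If $\nu(p)=\nu(q)$, these points converge to $q$, and $p=q$. Otherwise we rotate $\R^3$ so that $\nu(q)=\psi(a)$ and $\nu(p)=\psi(b_1)$, with $a\ne b_1$. Let $\tau$ be a lift over a small disc around $b_1$, with values in the ball and with $\tau(b_1)=p$. Choose $b_0$ in this disc, not collinear with $a$ and $b_1$, such that $\tau(b_0)$ is visible.

Suppose that $b$ is the first point of the segment $[b_0,b_1]$ such that $\tau(b)$ is not visible. The lifts of the segments from $a$ to the points of $[b_0,b)$ define a lift $\sigma$ over the open triangle with vertices $a$, $b_0$, $b$. Near $a$ and $b$ it agrees with the local lifts through $q$ and $\tau(b)$. So $\sigma$ extends over two small discs centred at these vertices.

Choose affine coordinates $\xi$ in which $a=(-1,0)$, $b=(1,0)$ and the triangle lies in $\{\xi_2<0\}$. For small $\epsilon>0$ and $-1\le\lambda\le1$ we define the connected open sets
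\[
G_\lambda=\{|\xi_1|<1,\ -2\epsilon<\xi_2<\epsilon(\xi_1^2-\lambda)\}.
\]
The lift $\sigma$ is defined on $G_1$. Let $\lambda\in[-1,1]$ be the least number such that $\sigma|G_1$ extends to a lift over $G_\lambda$; it exists because extensions are unique. We denote the extension again by $\sigma$. Near the two vertical sides it agrees with the lifts over the two discs.

Every point of $G_\lambda$ can be reached from $a$ by a segment of length $O(\epsilon)$, a horizontal segment, and another segment of length $O(\epsilon)$. Therefore, if $\epsilon$ was chosen small enough,
\[
\varrho(q,\sigma(x))\le\dist(\psi(a),\psi(b))+O(\epsilon)<R(q)\qquad\textrm{for $x\in G_\lambda$.}
\]
In particular $\sigma(G_\lambda)\subseteq M\setminus C'$.

Let $\bar x$ be a point of the upper parabolic side of $G_\lambda$, with $|\bar\xi_1|<1$. Near $\bar x$, the region on or below the parabola
\[
\xi_2=\epsilon(\xi_1^2-\lambda)-\tfrac\epsilon2(\xi_1-\bar\xi_1)^2
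\]
lies in $G_\lambda\cup\{\bar x\}$. An affine map of determinant $1$ takes this parabola to $\{x_2=x_1^2\}$ and $\bar x$ to $0$. By Section \ref{sec lifts} and Remark \ref{rmk invariance}, Theorem \ref{thm concave} applies with $\phi$ equal to a small multiple of $d(q,\sigma(\cdot))$. So there are points $x_j\to\bar x$ in $G_\lambda$ such that $\sigma(x_j)$ is bounded. By completeness a subsequence converges to a point of $\overline{M\setminus C'}\subseteq U$.

The local inverse of $\nu$ at this point is a lift over a neighbourhood of $\bar x$. We take this neighbourhood to be a rectangle centred at $\bar x$ in the coordinates $(\xi_1,\xi_2-\epsilon\xi_1^2)$. Its intersection with $G_\lambda$ is connected, so the new lift agrees there with $\sigma$. Such rectangles also exist at the two ends of the parabolic side, thanks to the two discs. A non-empty intersection of two rectangles is connected and meets $G_\lambda$, so all these lifts agree on their overlaps.

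By compactness $\sigma$ extends beyond the parabolic side, and the minimality of $\lambda$ forces $\lambda=-1$. But $G_{-1}$ contains the open segment from $a$ to $b$. Hence $\tau(b)$ is visible, a contradiction.
\end{proof}

\begin{lemma}\label{lem diameter}
Suppose $q\in M\setminus C'$ and $R(q)=\pi$. Then every point $p$ of the component of $U$ containing $q$ satisfies $\varrho(p,q)\le\pi$, and it is visible from $q$ unless $\nu(p)=-\nu(q)$.
\end{lemma}

\begin{proof}
A point $p$ with $\varrho(p,q)=\pi$ is a limit of points of $B_\varrho(q,\pi)$. These are visible by Lemma \ref{lem visible}, so $\nu(p)=-\nu(q)$. Hence $\{\varrho(\cdot,q)=\pi\}$ is a closed discrete subset of $U$. Such a set does not disconnect a surface, so $\varrho(\cdot,q)$ cannot exceed $\pi$ on the component.
\end{proof}

\begin{theorem}\label{thm ends}
If a complete $C^1$-immersion $X:M\to\R^3$ satisfies {\rm(E)} outside a compact set, then $\mu(M)<\infty$.
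\end{theorem}

\begin{proof}
We may assume that $M$ is not compact and, enlarging $C$, that $C\ne\varnothing$. Then every component of $U$ meets $C'$, and Lemma \ref{lem diameter} gives $\varrho(q,C'\cap U)\le\pi$ for every $q\in M\setminus C'$.

Let $C''$ be a compact neighbourhood of $C'$ and let $N=M\setminus{\rm interior}(C'')$. Every path from $N$ to $C'$ meets the compact set $\partial C''$. Hence $\varrho(\cdot,\partial C'')\le\pi$ on $N$, and there is $\epsilon>0$ such that $R\ge4\epsilon$ on $N$. If $q\in N$, then $R\ge3\epsilon$ on $B_\varrho(q,\epsilon)$. By Lemma \ref{lem visible}, any two points of this ball are visible from each other. So $\nu$ maps $B_\varrho(q,\epsilon)$ isometrically into $\Sp$. In particular the ball is totally bounded, and it has area at most $4\pi$ by (E2).

Let $N_j=\{p\in N:\varrho(p,\partial C'')\le j\epsilon/4\}$. The set $N_0$ is compact, and every point of $N_{j+1}$ is at distance less than $\epsilon/2$ from $N_j$. If $N_j$ is totally bounded, it follows that $N_{j+1}$ is covered by finitely many balls $B_\varrho(q,\epsilon)$ with $q\in N$, and so it is totally bounded too. Since $N=N_j$ for large $j$, finitely many of these balls cover $N$. Thus $\mu(N)<\infty$, and $\mu(M)<\infty$.
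\end{proof}

\begin{theorem}\label{thm Efimov}
No complete $C^1$-immersion $X:M\to\R^3$ satisfies {\rm(E)} on $M$.
\end{theorem}

\begin{proof}
Suppose that $C=\varnothing$. Then Lemma \ref{lem diameter} applies at every point. It shows that $\nu$ is injective, so $\mu(M)\le4\pi$. It also shows that the open set $\nu(M)$ contains the shortest arc between any two of its points which are not antipodal. Hence either $\nu(M)=\Sp$, or $\nu(M)$ lies in an open hemisphere.

In the first case $M$ is compact. At a maximum point of a linear function the surface lies on one side of its tangent plane, which contradicts Lemma \ref{lem sectors}.

In the second case we may assume that $\nu_3>0$, so that $(X_1,X_2)$ is a local $C^1$-diffeomorphism. Each component of a level set of $X_1$ is a $C^1$-curve without boundary, closed in $M$, on which $X_2$ is strictly monotone. It is therefore non-compact, and it has infinite length by completeness. Since $X_1$ is $1$-Lipschitz and its image is an open interval, the coarea formula gives $\mu(M)=\infty$, a contradiction.
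\end{proof}

\section{Sobolev and H\"older isometric immersions}

Let $(M,g)$ be a smooth connected oriented Riemannian surface with Gauss curvature $K$.

\begin{lemma}\label{lem degree}
Let $X:M\to\R^3$ be an isometric immersion of class $C^1\cap W^{2,2}_{\rm loc}$, or of class $C^{1,\alpha}_{\rm loc}$ with $\alpha>\frac23$. Let $V$ be a disc with compact closure in a coordinate chart, and let $\varphi\in C_c(\Sp\setminus\nu(\partial V))$. Then
\begin{equation}\label{eq degree}
\int_V\varphi(\nu)\,K\,d\mu=\int_{\Sp}\varphi\,\deg(\nu,V,\cdot)\,d\Haus^2 .
\end{equation}
In the first case $\nu\in W^{1,2}_{\rm loc}$ and its Jacobian equals $K$ almost everywhere.
\end{lemma}

\begin{proof}
The H\"older case is proved by Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}. The Sobolev case is standard, and we recall the argument. The mollifications $X_\epsilon$ are immersions near $\overline V$. Their induced metrics and their Gauss maps converge to $g$ and $\nu$, uniformly and in $W^{1,2}$. Let $\omega$ be the area form of $\Sp$. Then $K_\epsilon\,d\mu_\epsilon=\nu_\epsilon^*\omega\to\nu^*\omega$ in $L^1$. On the other hand $K_\epsilon\,d\mu_\epsilon$ is the exterior derivative of a connection form which is linear in the first derivatives of the metric. So it converges to $K\,d\mu$ in distributions, and $\nu^*\omega=K\,d\mu$. Finally \eqref{eq degree} holds for $X_\epsilon$ and passes to the limit.
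\end{proof}

\begin{theorem}\label{thm isometric}
Suppose that $(M,g)$ is complete, has infinite area and satisfies $K\le-1$. If $X$ is as in Lemma \ref{lem degree}, then the set of its branch points is unbounded. If $X\in C^1\cap W^{2,2}_{\rm loc}$, this set is also discrete.
\end{theorem}

\begin{proof}
The set $C$ of branch points is closed. Let $V$ be a small disc such that $\nu$ is injective on $\overline V$. Then $\deg(\nu,V,\cdot)$ is identically $1$ or identically $-1$ on $\nu(V)$. Since $K<0$, formula \eqref{eq degree} shows that it is $-1$, and that
\[
\Haus^2(\nu(S))=\int_S|K|\,d\mu\ge\mu(S)\qquad\textrm{for every Borel set $S\subseteq V$.}
\]
By countable additivity $X$ satisfies (E) on $M\setminus C$. Since $\mu(M)=\infty$, Theorem \ref{thm ends} shows that $C$ is not compact, hence not bounded.

For the last assertion we use a theorem of Iwaniec and \v{S}ver\'ak \cite{IS}: a planar $W^{1,2}$-map $f$ with $\det Df>0$ almost everywhere and $|Df|^2/\det Df\in L^1$ is the composition of a homeomorphism and a holomorphic function. By Lemma \ref{lem degree}, it applies to $\nu$ in local coordinates, after a reflection. Hence the branch points are isolated.
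\end{proof}

\begin{remark}
A complete simply connected surface with $K\le-1$ has infinite area by the Cartan--Hadamard theorem, so Theorem \ref{intro isometric} follows. In particular, no $C^{1,1}_{\rm loc}$ isometric immersion of the hyperbolic plane in $\R^3$ has only finitely many branch points.
\end{remark}

\end{document}
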